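\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{An Approximation Theorem for Monadically Dependent Graph Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every monotone maximization problem definable in first-order logic has a polynomial-time $n^{o(1)}$-approximation on every monadically dependent graph class. The case of nowhere dense classes answers a question of Dvo\v{r}\'ak. Unless $\mathrm P=\mathrm{NP}$, no other hereditary class has this property. The proof splits the vertex set into $n^{o(1)}$ parts, on each of which first-order optimization problems about the whole graph can be solved exactly.
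\end{abstract}

\section{Introduction}\label{sec:intro}

This note establishes the following approximation metatheorem. Its terms are explained informally below and defined in Section~\ref{sec:prelim}.

\begin{theorem}[Approximation theorem]\label{thm:main}
Let $\C$ be a monadically dependent graph class, and let $\phi(\bar X)$ be a first-order formula, or more generally a solution-restricted formula, that is monotone on $\C$. There is a deterministic polynomial-time algorithm which, given an $n$-vertex graph $G\in\C$ with non-negative weights, finds a solution of $\phi$ whose weight is within a factor $O(n^{o(1)})$ of the maximum.
\end{theorem}

A \emph{solution} is a tuple of vertex sets satisfying $\phi$, and $\phi$ is \emph{monotone} if solutions are closed under taking subsets. The quantifiers of $\phi$ range over the whole graph. First-order examples include distance-$d$ independent sets, and sets that contain no closed neighborhood. Solution-restricted formulas may also quantify over subsets of the solution, which covers, for instance, induced forests.

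Monadically dependent classes are those in which first-order logic cannot encode all graphs, even with the help of vertex colors. They include all nowhere dense classes \cite{AA14} and all classes of bounded twin-width or bounded merge-width \cite{DT25}. Among hereditary classes, they are the exact limit of Theorem~\ref{thm:main}, see Corollary~\ref{cor:dichotomy}.

The proof rests on \emph{barriers}. A barrier is a chain of vertex sets $B_0\subseteq\dots\subseteq B_r$ in which the edges that skip a layer follow a bounded number of patterns. We prove two statements about them.
\begin{enumerate}
\item Suppose that a set $Y$ has a hierarchical decomposition in which a barrier shields each piece from the rest of $Y$. Then a best solution contained in $Y$ can be found exactly (Theorem~\ref{thm:exact}).
\item In a monadically dependent class, the vertex set can be partitioned into $O(n^\eps)$ such sets $Y$ (Theorem~\ref{thm:partition}).
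\end{enumerate}

The first statement uses the main idea of the locality theorem of Dreier and Toru\'nczyk \cite{DT26}: a scatter sentence may count \emph{any} inclusion-wise maximal scattered set, and the choice is ours. They use this freedom to avoid the independent set problem. We use it to make the count additive. If the set is built greedily starting from the middle of a barrier, its size is a constant, plus a term that depends only on the inside, plus a term that depends only on the outside. The second statement is combinatorial and takes up most of the proof.

\paragraph{Comparison with the work of Dvo\v{r}\'ak.}
Dawar, Grohe, Kreutzer, and Schweikardt \cite{DGKS06} gave approximation schemes for first-order optimization problems on proper minor-closed classes. Dvo\v{r}\'ak \cite{Dvo22} proved that monotone maximization problems, in the form considered here, have constant-factor approximations on classes of bounded expansion. His proof uses a quantifier elimination procedure specific to those classes. He asked whether an $O(n^{o(1)})$-approximation exists on nowhere dense classes. Theorem~\ref{thm:main} gives a positive answer in a much larger setting, and solution-restricted formulas are taken from his paper. We also follow his overall plan of restricting the solution to one of a few tractable sets. His other question, about minimization, is not treated here.

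\paragraph{Comparison with work on dense classes.}
Berg\'e, Bonnet, D\'epr\'es, and Watrigant \cite{BBDW23} gave $n^\eps$-approximations for independent set, coloring, and several related problems on graphs of bounded twin-width, given a contraction sequence. Dumas \cite{Dum26} gave a constant-factor approximation for distance-$2$ independent set on graphs of bounded merge-width. These results concern specific problems, and for them the ratio can be better than ours. Theorem~\ref{thm:main} applies to all monotone formulas and needs no decomposition as input.

First-order model checking was recently shown to be fixed-parameter tractable on monadically dependent classes \cite{DMT26}, and these classes were shown to have almost bounded merge-width \cite{DMPT26}. Model checking tests a given solution, whereas we must search among exponentially many. We use neither result. Our structural inputs are flip-separability \cite{BBE25}, definable flips \cite{BDG22,Tor23}, and almost linear neighborhood complexity \cite{DMMPT26}. The graph $\Gamma_S$ of Section~\ref{sec:resolution} is a variant of the metric conversion of \cite{BBE25}. The refinement step of Section~\ref{sec:clustering} is related to the low-crossing partitions of \cite{CW89} and to their use for neighborhood covers in \cite{DEM24}.

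\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} contains the definitions and the results we rely on. It also states Theorems~\ref{thm:exact} and~\ref{thm:partition}, and derives two corollaries of Theorem~\ref{thm:main}. Section~\ref{sec:proof} proves the three theorems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. We write $V$ for the vertex set of the input graph $G$, and $n=|V|$. The open and closed neighborhoods of $v$ are $N(v)$ and $N[v]$. For a graph $\Gamma$ and a set $P$, let $N^\Gamma_i(P)$ be the set of vertices at distance at most $i$ from $P$ in $\Gamma$. The \emph{trace} of a vertex $v$ on a set $Z$ is $N(v)\cap Z$, taken in $G$. Unions and inclusions of tuples of sets are coordinatewise. Arithmetic on weights is counted at unit cost.

\subsection{Maximization problems and scatter sentences}

\paragraph{Problems.}
Let $\bar X=(X_1,\dots,X_\ell)$ be a tuple of set variables. A \emph{solution-restricted formula} has the form
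\begin{equation}\label{eq:formula}
\phi(\bar X)\ =\ Q_1U_1\subseteq\textstyle\bigcup\bar X\ \ \cdots\ \ Q_dU_d\subseteq\bigcup\bar X\ \ \psi(\bar X,\bar U),
\end{equation}
where $Q_j\in\{\exists,\forall\}$ and $\psi$ is first-order. The case $d=0$ gives the first-order formulas.

A \emph{solution} in $G$ is a tuple $\bar X$ of vertex sets with $G\models\phi(\bar X)$. The formula is \emph{monotone on $\C$} if, in every $G\in\C$, every tuple contained in a solution is a solution. In that case a solution exists if and only if the tuple of empty sets is one. This is easy to test, and we assume that it holds.

\emph{Weights} are numbers $w(v,J)\ge0$, for $v\in V$ and $J\subseteq\{1,\dots,\ell\}$, with $w(v,\emptyset)=0$. The weight of $\bar X$ is $\sum_v w(v,\{i: v\in X_i\})$. A ratio is $O(n^{o(1)})$ if it is $O(n^\eps)$ for every $\eps>0$.

\paragraph{Scatter sentences.}
A set is \emph{$\rho$-scattered} in a structure $A$ if its elements have pairwise distance greater than $\rho$ in the Gaifman graph. A formula $\beta(x)$ is \emph{$h$-local} if its truth at $v$ depends only on the substructure induced by the radius-$h$ ball around $v$.

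A \emph{selection rule} assigns to each structure $A$, radius $\rho$, and formula $\beta(x)$ an inclusion-wise maximal $\rho$-scattered subset of $\{v: A\models\beta(v)\}$. The sentence $\mathbf{scatter}(\rho,\beta,t)$ holds in $A$ if the selected set has at least $t$ elements. We need the main result of \cite{DT26} only for sentences.

\begin{theorem}[\cite{DT26}]\label{thm:locality}
For every $q\ge1$ there is $h\ge1$ such that the following holds for every finite relational signature and every selection rule. Each first-order sentence of quantifier rank at most $q$ is equivalent to a computable boolean combination of sentences $\mathbf{scatter}(\rho,\beta,t)$. Here $\rho\le h$, and $\beta$ is an $h$-local first-order formula with distance atoms, of quantifier rank at most $q$.
\end{theorem}

\subsection{Monadic dependence}

A \emph{coloring} of a graph is an expansion by unary predicates. A class $\C$ is \emph{monadically dependent} if there is no first-order formula $\theta(x,y)$ with the following property: for all $m$ and $F\subseteq\{1,\dots,m\}^2$, some coloring of a graph in $\C$ has vertices $a_i,b_j$ such that $\theta(a_i,b_j)$ holds exactly when $(i,j)\in F$.

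Two consequences are immediate. The neighborhoods in graphs from $\C$ form set systems of bounded VC-dimension. Also, the graphs defined by one fixed formula on vertex subsets of colorings of graphs from $\C$ form a monadically dependent class.

\paragraph{Neighborhoods and flips.}
We use the following three results.

\begin{theorem}[\cite{DMMPT26}]\label{thm:nbhd}
For every monadically dependent class $\D$ and $\delta>0$ there is $b$ such that $|\{N(v)\cap A: v\in V(H)\}|\le b|A|^{1+\delta}$ for all $H\in\D$ and all nonempty $A\subseteq V(H)$.
\end{theorem}

For a partition $\mathcal P$ of $V$, a \emph{$\mathcal P$-flip} of $G$ is obtained by complementing the adjacency between some pairs of parts, where a part may be paired with itself. It is a \emph{$k$-flip} if $|\mathcal P|\le k$.

\begin{theorem}[Flip-separability, \cite{BBE25}]\label{thm:flipsep}
For every monadically dependent class $\C$, radius $R$, and $\eta>0$ there is $k$ with the following property. For all $G\in\C$ and $P\subseteq V$ with $|P|\ge1/\eta$, there is a $k$-flip of $G$ in which every ball of radius $R$ contains at most $\eta|P|$ vertices of $P$.
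\end{theorem}

A vertex $s$ \emph{separates} two distinct vertices $x,x'$ if $s\in\{x,x'\}$ or $s$ is adjacent in $G$ to exactly one of them. For $S\subseteq V$, write $x\approx_Sx'$ if $x=x'$ or no vertex of $S$ separates them. This is an equivalence relation with at most $|S|+2^{|S|}$ classes, which we call the \emph{$S$-classes}. An \emph{$S$-flip} is a flip with respect to the $S$-classes.

\begin{theorem}[\cite{BDG22,Tor23}]\label{thm:definable}
For all $k,d$ there is $s$ such that the following holds. If $G$ has VC-dimension at most $d$ and $G'$ is a $k$-flip of $G$, then there are a set $S$ with $|S|\le s$ and an $S$-flip $G''$ of $G$ such that vertices adjacent in $G''$ have distance at most $5$ in $G'$.
\end{theorem}

\paragraph{Hitting sets.}
The next statement combines the $\eps$-net theorem with the algorithm of Br\"onnimann and Goodrich.

\begin{theorem}[\cite{HW87,BG95}]\label{thm:hitting}
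For every $d$ there are a function $g$ and a deterministic polynomial-time algorithm with the following property. Given a set system of VC-dimension at most $d$ that has a fractional hitting set of total weight at most $\tau$, the algorithm finds a hitting set of size at most $g(\tau)$.
\end{theorem}

\paragraph{Two equivalence relations.}
In a monadically dependent class, two definable partitions cannot cross like the rows and columns of a large grid. We need the following quantitative form of this standard fact.

\begin{lemma}\label{lem:grid}
Let $\C$ be monadically dependent and let $\theta_1,\theta_2$ be formulas. For all sufficiently large $c$ the following holds. Suppose that, in a coloring of a graph from $\C$, these formulas define equivalence relations on a set $W$, with at most $a$ and at most $b$ classes, respectively. Then their common refinement has at most $cba^{1-1/c}+ca$ classes.
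\end{lemma}

\begin{proof}
Suppose that $c$ classes of $\theta_1$ all intersect $c$ classes of $\theta_2$. Pick a vertex $x_{ij}$ in each intersection. Given $F\subseteq\{2,\dots,c\}^2$, mark the vertices $x_{ij}$ with $(i,j)\in F$ by a new color $M$. The formula $\exists z\,(M(z)\wedge\theta_1(x,z)\wedge\theta_2(z,y))$ holds of $(x_{i1},x_{1j})$ exactly when $(i,j)\in F$. By monadic dependence, this is impossible for large $c$.

So the bipartite graph of intersecting classes contains no $K_{c,c}$. Its edges are the classes of the common refinement, and the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST54} gives the bound.
\end{proof}

\subsection{Barriers and decompositions}

An \emph{$r$-barrier} in $G$ is a chain $B=(B_0\subseteq B_1\subseteq\dots\subseteq B_r)$ of subsets of $V$. It has \emph{order at most $k$} if, for every $i<r$, the vertices of $B_i$ have at most $k$ distinct traces on $V\setminus B_{i+1}$.

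An \emph{$(r,k)$-decomposition} of a set $Y\subseteq V$ is a rooted binary tree with leaf set $Y$, together with an $r$-barrier $B$ of order at most $k$ for every node $u$, such that
\[
Y_u\subseteq B_0\qquad\text{and}\qquad Y\cap B_r=Y_u .
\]
Here $Y_u$ is the set of leaves below $u$. The barriers are chains in $G$, and in general they contain many vertices outside $Y$. We can now state the two halves of the proof.

\begin{theorem}[Exact optimization]\label{thm:exact}
For every solution-restricted formula $\phi$ there are $r,a\in\N$ and a function $f$ with the following property. Given any weighted graph $G$ and an $(r,k)$-decomposition of a set $Y\subseteq V$, one can find in time $f(k)\cdot n^a$ a heaviest solution of $\phi$ in $G$ among those with $\bigcup\bar X\subseteq Y$, or report that there is none.
\end{theorem}

\begin{theorem}[Partition theorem]\label{thm:partition}
For every monadically dependent class $\C$ and $r\ge1$ there is $a\in\N$ such that for every $\eps>0$ there is $k\in\N$ with the following property. Given $G\in\C$, one can compute in time $O(n^a)$ a partition of $V$ into $O(n^\eps)$ sets, together with an $(r,k)$-decomposition of each of them. The hidden constants depend on $\C$, $r$, and $\eps$.
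\end{theorem}

\paragraph{Consequences.}
Theorem~\ref{thm:main} yields a dichotomy for hereditary classes.

\begin{corollary}\label{cor:dichotomy}
Assume $\mathrm P\ne\mathrm{NP}$. A hereditary graph class $\C$ is monadically dependent if and only if every monotone first-order maximization problem has a polynomial-time $O(n^{o(1)})$-approximation on $\C$.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:main}. Suppose that $\C$ is not monadically dependent. By \cite{DMT24}, it efficiently interprets all graphs. That is, there are formulas $\nu(x)$ and $\theta(x,y)$ and a polynomial-time algorithm which, given a graph $F$, outputs $G\in\C$ such that $\theta$ defines a copy of $F$ on the set defined by $\nu$.

Let $\phi(X)$ say that all vertices of $X$ satisfy $\nu$ and no two of them satisfy $\theta$. This formula is monotone, and its solutions in $G$ correspond to the independent sets of $F$. The size of $G$ is polynomial in $|V(F)|$. Hence, for some $\gamma>0$, an $O(n^\gamma)$-approximation for $\phi$ approximates the independence number of $F$ within $O(|V(F)|^{1/2})$. This is NP-hard \cite{Zuc07}.
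\end{proof}

It also applies to covering problems such as chromatic number and vertex arboricity.

\begin{corollary}
Let $\C$ and $\phi(X)$ be as in Theorem~\ref{thm:main}, with a single set variable. The least number of solutions needed to cover $V$ has a polynomial-time $O(n^{o(1)})$-approximation on $\C$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} repeatedly, with weight $1$ on the uncovered vertices and $0$ elsewhere. Let $\alpha$ be its ratio, and suppose that $p$ solutions cover $V$. Each round covers at least a $1/(\alpha p)$ fraction of the uncovered vertices, so $\alpha p\ln n+1$ rounds suffice.
\end{proof}

\section{Proof of the approximation theorem}\label{sec:proof}

\subsection{Exchange lemma}

We first show that only a bounded amount of information passes through a barrier.

\begin{lemma}\label{lem:exchange}
For every first-order formula $\psi(\bar X)$ there are $r,a\in\N$ and a function $f$ with the following property. Let $B$ be an $r$-barrier of order at most $k$ in a graph $G$. One can assign a \emph{signature} $\sig_B(\bar X)$ to every tuple $\bar X$ of subsets of $B_0$ so that:
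\begin{enumerate}
\item signatures take at most $f(k)$ values and are computable in time $f(k)\cdot n^a$;
\item if $\sig_B(\bar X)=\sig_B(\bar X')$, then for every tuple $\bar Z$ of subsets of $V\setminus B_r$,
\[
G\models\psi(\bar X\cup\bar Z)\quad\Longleftrightarrow\quad G\models\psi(\bar X'\cup\bar Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\ge1$ bound the quantifier rank of $\psi$. Take $h$ from Theorem~\ref{thm:locality} and set $r=3h$. Let $\lambda(v)$ be the least $i$ with $v\in B_i$, and let $\lambda(v)=r+1$ for $v\notin B_r$. Let $G^*$ be obtained from $G$ by deleting all edges $uv$ with $|\lambda(u)-\lambda(v)|\ge2$.

For $i<r$, partition $B_i$ into classes $C_{i,1},\dots,C_{i,k}$, some possibly empty, according to the trace on $V\setminus B_{i+1}$. Let $T_{i,j}$ be the common trace of the class $C_{i,j}$. Two vertices are adjacent in $G$ if and only if they are adjacent in $G^*$, or one lies in $C_{i,j}$ and the other in $T_{i,j}$ for some $i,j$. Define three zones:
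\[
I=\{v:\lambda(v)\le h\},\qquad M=\{v:h<\lambda(v)\le2h\},\qquad O=\{v:\lambda(v)>2h\}.
\]
Let $A(\bar X,\bar Z)$ be the graph $G^*$ colored by the sets $C_{i,j}$, $T_{i,j}$, $I$, $M$, $O$, and $\bar X\cup\bar Z$. Replacing the edge atoms of $\psi$ gives a sentence $\psi^*$ of quantifier rank at most $q$, depending only on $\psi$ and $k$, such that
\[
G\models\psi(\bar X\cup\bar Z)\quad\Longleftrightarrow\quad A(\bar X,\bar Z)\models\psi^*.
\]

Apply Theorem~\ref{thm:locality} to $\psi^*$ with the following selection rule. Scan the vertices satisfying $\beta$: first those in $M$, then those in $I$, then those in $O$, using a fixed order within each zone. Select a vertex if it has distance greater than $\rho$ from all vertices selected so far.

Consider a sentence $\mathbf{scatter}(\rho,\beta,t)$ in the resulting boolean combination. The Gaifman graph of $A(\bar X,\bar Z)$ is $G^*$, and $\lambda$ changes by at most $1$ along each of its edges. We have $\lambda=0$ on $\bar X$ and $\lambda=3h+1$ on $\bar Z$, and $\beta$ is $h$-local. So the truth of $\beta$ on $M$ depends on neither $\bar X$ nor $\bar Z$. On $I$ it does not depend on $\bar Z$, and on $O$ it does not depend on $\bar X$. Moreover, $I$ and $O$ have distance greater than $h\ge\rho$, so a vertex selected in $I$ never blocks a vertex in $O$. Hence the number of selected vertices has the form
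\[
s_M+s_I(\bar X)+s_O(\bar Z),
\]
where the three terms count the selected vertices in the three zones.

Let $\sig_B(\bar X)$ list the numbers $\min(t,s_I(\bar X))$ over all scatter sentences in the combination. Together with $\bar Z$, this list determines the truth of each of these sentences, and hence of $\psi^*$. The number of possible lists depends only on $\psi$ and $k$. To compute the list, run the scans with $\bar Z$ empty. Each $\beta$ has quantifier rank at most $q$, so this takes time $f(k)\cdot n^{O(q)}$.
\end{proof}

Theorem~\ref{thm:exact} now follows by dynamic programming with representative partial solutions. The plans in the proof serve only to handle the set quantifiers. For a first-order formula, a plan is just a tuple of sets.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $\phi$ be as in \eqref{eq:formula}, and take $r$ from Lemma~\ref{lem:exchange} applied to $\psi$.

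A \emph{plan in $P\subseteq V$} is a rooted tree whose leaves all have depth $d$ and are labeled by $(\ell+d)$-tuples of subsets of $P$. A leaf has the truth value of $\psi$ on its label. A node of depth $j-1$ takes the disjunction of the values of its children if $Q_j=\exists$, and their conjunction otherwise. The \emph{value} of the plan is that of its root.

The \emph{full plan} of $\bar X$ has one node of depth $j$ for each choice of $U_1,\dots,U_j\subseteq\bigcup\bar X$, and its leaves are labeled $(\bar X,\bar U)$. Its value is the truth value of $\phi(\bar X)$. The \emph{product} of two plans in disjoint sets consists of the pairs of nodes of equal depth, and a pair of leaves is labeled by the union of their labels. The product is associative and commutative. For tuples in disjoint sets, the full plan of their union is the product of their full plans.

Let $u$ be a node of the decomposition, with barrier $B$. Two plans in $Y_u$ are \emph{interchangeable} if their products with every plan in $Y\setminus Y_u$ have equal values. Give each leaf of a plan in $Y_u$ the signature $\sig_B$ of its label, and give each inner node the set of signatures of its children. Since $Y_u\subseteq B_0$ and $Y\setminus Y_u\subseteq V\setminus B_r$, Lemma~\ref{lem:exchange} and induction on the height show that plans with the same root signature are interchangeable. We \emph{prune} a plan by keeping, at each node, one child of each signature. This preserves the root signature and leaves a plan whose size is bounded in terms of $k$ and $\phi$.

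Going up the decomposition, we compute for each node $u$ a bounded number of pairs $(\bar X,\pi)$, where $\bar X$ is a tuple in $Y_u$ and $\pi$ is a plan of bounded size. We maintain two properties:
\begin{itemize}
\item in each stored pair, $\pi$ is interchangeable with the full plan of $\bar X$;
\item for every tuple $\bar X'$ in $Y_u$, some stored pair $(\bar X,\pi)$ has $\bar X$ at least as heavy as $\bar X'$ and $\pi$ interchangeable with the full plan of $\bar X'$.
\end{itemize}
At a leaf we store all tuples with their full plans. At an inner node we combine the stored pairs of the two children in all ways, by union and product. Both properties hold for the result, because weights are additive and the two factors of a product can be exchanged one after the other. We then prune the plans and keep a heaviest pair for each root signature. This preserves both properties.

At the root, interchangeable plans have equal values. We return a heaviest stored tuple whose plan is true, if there is one. Each of the $O(n)$ nodes requires a bounded number of signature computations.
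\end{proof}

\subsection{Resolution lemma}\label{sec:resolution}

We turn to the partition theorem. Theorem~\ref{thm:flipsep} provides a flip with small balls, but the number of colors needed to describe this flip grows as the balls get smaller. We replace it by a graph that is defined by a single formula.

An \emph{odd quadruple} is a tuple $(x,y,x',y')$ of four distinct vertices such that either $xy$ is an edge of $G$ and $xy',x'y,x'y'$ are non-edges, or $xy$ is a non-edge and the other three pairs are edges. For $S\subseteq V$, let $\Gamma_S$ be the graph on $V$ in which $x$ and $y$ are adjacent if there is an odd quadruple $(x,y,x',y')$ with $x\approx_Sx'$ and $y\approx_Sy'$. When $S$ is given as a color, $\Gamma_S$ is defined by a first-order formula that does not depend on $|S|$.

\begin{observation}\label{obs:traces}
Let $t$ be the number of $S$-classes. If $X,Z\subseteq V$ are disjoint and no edge of $\Gamma_S$ joins them, then the vertices of $X$ have at most $t2^t$ distinct traces on $Z$.
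\end{observation}

\begin{proof}
Let $C,C'$ be $S$-classes, and consider the adjacency matrix of $G$ with rows $X\cap C$ and columns $Z\cap C'$. A $2\times2$ submatrix with an odd number of ones would give an edge of $\Gamma_S$ between $X$ and $Z$. So any two rows are equal or complementary. Thus the vertices of $X\cap C$ have at most two traces on each set $Z\cap C'$, and at most $2^t$ traces on $Z$.
\end{proof}

\begin{lemma}\label{lem:resolution}
Let $\C$ be monadically dependent and $R\ge1$. For every $\eta>0$ there is $s$ with the following property. Given $G\in\C$ and $P\subseteq V$ with $|P|\ge4/\eta$, one can compute a set $S$ with $|S|\le s$ such that
\[
|N^{\Gamma_S}_R(\{v\})\cap P|\le\eta|P|\qquad\text{for all }v\in P.
\]
The running time is polynomial, of a degree that depends only on $\C$ and $R$.
\end{lemma}

\begin{proof}
We first show that such a set exists. Apply Theorem~\ref{thm:flipsep} with radius $15R$ and $\eta/4$ to obtain a flip $G'$. Apply Theorem~\ref{thm:definable} to $G'$ to obtain a set $S^*$ of bounded size $s^*$ and an $S^*$-flip $G''$.

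Let $(x,y,x',y')$ witness an edge of $\Gamma_{S^*}$. The pairs $xy,xy',x'y,x'y'$ join the same two $S^*$-classes, so $G''$ flips all of them or none. Hence $G''$ contains either the edge $xy$ or the path $x,y',x',y$. It follows that $\dist_{G'}(x,y)\le15$. So every ball of radius $R$ in $\Gamma_{S^*}$ contains at most $\eta|P|/4$ vertices of $P$.

To find a suitable set, we round a linear program. For distinct $u,v\in P$, a \emph{link} from $u$ to $v$ is a sequence $\pi$ of odd quadruples $(x_i,y_i,x_i',y_i')$, for $1\le i\le j$ and some $j\le R$, with $x_1=u$, $y_i=x_{i+1}$ for $i<j$, and $y_j=v$. Let $\Sep(\pi)$ be the set of vertices that separate $x_i$ from $x_i'$, or $y_i$ from $y_i'$, for some $i$. For every set $S$,
\[
\dist_{\Gamma_S}(u,v)>R\quad\Longleftrightarrow\quad S\text{ intersects $\Sep(\pi)$ for every link $\pi$ from $u$ to $v$.}
\]
There are $n^{O(R)}$ links. Each set $\Sep(\pi)$ is a boolean combination of $O(R)$ neighborhoods and singletons. So these sets form a system whose VC-dimension is bounded in terms of $\C$ and $R$.

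Minimize $\sum_{z\in V}\xi_z$ over non-negative variables $\xi_z$ and $\zeta_{uv}$, subject to
\[
\zeta_{uv}+\sum_{z\in\Sep(\pi)}\xi_z\ge1\quad\text{for each link $\pi$ from $u$ to $v$},
\qquad
\sum_{v\in P\setminus\{u\}}\zeta_{uv}\le\frac{\eta|P|}{4}\quad\text{for each $u\in P$}.
\]
The set $S^*$ gives an integral solution, so the optimum is at most $s^*$. Take an optimal solution. Then $2\xi$ is a fractional hitting set for the sets $\Sep(\pi)$ of all links between pairs with $\zeta_{uv}<1/2$. Theorem~\ref{thm:hitting} yields a hitting set $S$ for them, of size at most $s=g(2s^*)$. For each $u$, at most $\eta|P|/2$ vertices $v$ have $\zeta_{uv}\ge1/2$. So the ball of radius $R$ around $u$ in $\Gamma_S$ contains at most $\eta|P|/2+1\le\eta|P|$ vertices of $P$.
\end{proof}

\subsection{Clustering lemma}\label{sec:clustering}

The next lemma finds many mutually non-adjacent pieces in a graph with small neighborhoods. The fraction of vertices that it discards is controlled by the number of pieces, rather than by the size of the graph. This is what allows us to apply it recursively to an unbounded depth.

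\begin{lemma}\label{lem:clustering}
Let $\D$ be monadically dependent, $0<\eps<1$, and $m_0\in\N$. There is $\eta>0$ with the following property. Let $H\in\D$ have a nonempty vertex set $P$, and suppose that $|N[v]|\le\eta|P|$ for all $v\in P$. Then one can compute $m\ge m_0$ disjoint sets $P_1,\dots,P_m\subseteq P$ of a common size $p$, and a set $A\subseteq P$, such that:
\begin{enumerate}
\item no edge of $H$ joins two different sets $P_j$;
\item $m\,p^{1-\eps}\ge2|P|^{1-\eps}$;
\item two vertices $x,x'\in\bigcup_jP_j$ lie in the same set $P_j$ if and only if $N[x]\cap A=N[x']\cap A$.
\end{enumerate}
The running time is polynomial, of a degree that does not depend on $\eps$.
\end{lemma}

\begin{proof}
All neighborhoods in this proof are taken in $H$. Put $\delta=\eps/7$. The number $K$ defined below is always at least $1/\eta$, and we choose $\eta$ so small that every inequality claimed for large $K$ holds. In particular, by Theorem~\ref{thm:nbhd}, for large $K$,
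\begin{equation}\label{eq:cells}
|A|\le2K^{1+\delta}\quad\Longrightarrow\quad|\{N[v]\cap A:v\in P\}|\le K^{1+3\delta}.
\end{equation}
Passing from open to closed neighborhoods adds at most $|A|$ sets here.

\emph{Choosing the scale.}
Start with $U=P$. Let
\[
\Delta=\max_{v\in U}|N[v]\cap U|\qquad\text{and}\qquad K=|U|/\Delta .
\]
Build a set $A\subseteq U$ greedily, starting from the empty set. While some $v\in U$ has at least $\Delta/K^\delta$ vertices of $N[v]\cap U$ that are not yet dominated by $A$, add $v$ to $A$. Then $|A|\le K^{1+\delta}$. Let $W$ be the set of vertices of $U$ dominated by $A$.

If $|W|<|U|/2$, replace $U$ by $U\setminus W$ and start again. The new value of $\Delta$ is below $\Delta/K^\delta$. So the new value of $K$ exceeds $K^{1+\delta}/2$, which is at least $2^{1/\delta}K$ for large $K$. As $K\le|P|$, this can happen only finitely often, say $j$ times. At the end we have $K\ge2^{j/\delta}$ and $|U|\ge|P|/2^j$. Therefore
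\begin{equation}\label{eq:scale}
|U|\ge|P|/K^\delta\qquad\text{and}\qquad|W|\ge|U|/2.
\end{equation}
From now on, $U$, $W$, $\Delta$, and $K$ are fixed.

\emph{Refining.}
Partition $W$ into \emph{cells} according to the set $N[v]\cap A$. Every cell lies in the closed neighborhood of a vertex of $A$, so it has at most $\Delta$ vertices. A vertex $y$ \emph{splits} a cell if $N[y]$ contains some but not all of its vertices.

While some $y\in W$ splits more than $K^{3\delta}$ cells, add $y$ to $A$ and update the cells. Each step creates more than $K^{3\delta}$ new cells. After $\lceil K\rceil$ steps there would be more than $K^{1+3\delta}$ cells, while $|A|\le2K^{1+\delta}$ for large $K$. This contradicts \eqref{eq:cells}. So the process stops earlier, with at most $K^{1+3\delta}$ cells.

Call a cell \emph{big} if it has at least $\Delta/(4K^{3\delta})$ vertices. The other cells cover at most $K\Delta/4=|U|/4$ vertices. By \eqref{eq:scale}, the big cells cover at least $|U|/4$ vertices. For $y\in W$, the set $N[y]$ splits at most $K^{3\delta}$ cells and contains at most $4K^{3\delta}$ big cells. So it meets at most $e=\lceil5K^{3\delta}\rceil$ big cells.

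\emph{Selecting.}
Choose each big cell independently with probability $1/(2e)$. Keep a vertex $y$ if its cell is chosen and no other chosen cell meets $N[y]$. Kept vertices in different cells are non-adjacent. Each vertex of a big cell is kept with probability at least $1/(4e)$. So for large $K$, the expected number of kept vertices is at least $|U|/(16e)\ge|U|/K^{4\delta}$. The method of conditional expectations finds a choice that achieves this bound.

Let $p_1\ge p_2\ge\dots$ be the numbers of kept vertices in the individual cells, and choose $m$ to maximize $mp_m$. There are at most $K^2$ cells and $p_i\le mp_m/i$, so $\sum_ip_i\le mp_m(1+2\ln K)$. Put $p=p_m$. For large $K$ we obtain
\[
mp\ge|U|/K^{5\delta}.
\]
For $j\le m$, let $P_j$ consist of $p$ kept vertices of the $j$th cell. Properties 1 and 3 hold by construction. Since $p\le\Delta$, we have $m\ge K^{1-5\delta}\ge m_0$ for large $K$. Finally, by \eqref{eq:scale} and for large $K$,
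\[
m\,p^{1-\eps}\ \ge\ |U|\,K^{-5\delta}\Delta^{-\eps}\ =\ |U|^{1-\eps}K^{\eps-5\delta}\ \ge\ |P|^{1-\eps}K^{\eps-6\delta}\ \ge\ 2|P|^{1-\eps}.\qedhere
\]
\end{proof}

\subsection{Splitting lemma}

We now split the innermost set of a barrier into pieces that have barriers of their own. A new barrier is the intersection of the old one with a chain of balls in $\Gamma_S$. This multiplies the order by a constant, which we cannot afford at every level of a recursion. The main point of the next lemma is that for half of the pieces the bound on the order does not grow at all.

\begin{lemma}\label{lem:splitting}
Let $\C$ be monadically dependent, $r\ge1$, and $0<\eps<1$. There are $n_0,k_0,k_1\ge1$ with the following property. Let $G\in\C$, and let $B$ be an $r$-barrier of order at most $k_1$ in $G$ such that $P=B_0$ has at least $n_0$ vertices. Then one can compute a graph $\Gamma$ on $V$ and at least two nonempty sets $P_j\subseteq P$, for $j\in J$, such that the following holds. For nonempty $J'\subseteq J$, define a barrier $B^{J'}$ by
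\[
B^{J'}_i=B_i\cap N_i^\Gamma\Big(\bigcup_{j\in J'}P_j\Big).
\]
Then:
\begin{enumerate}
\item the sets $P_j$ have pairwise distance greater than $2r$ in $\Gamma$;
\item $\sum_{j\in J}|P_j|^{1-\eps}\ge|P|^{1-\eps}$;
\item every barrier $B^{J'}$ has order at most $k_0k_1$;
\item every barrier $B^{\{j\}}$ has order at most $k_1$.
\end{enumerate}
The running time is polynomial, of a degree that depends only on $\C$ and $r$.
\end{lemma}

\begin{proof}
For $G\in\C$ and arbitrary sets $S,P\subseteq V$, let $H(G,S,P)$ be the graph on $P$ in which two distinct vertices are adjacent if their distance in $\Gamma_S$ is at most $2r$. All these graphs are defined by one formula. So they form a monadically dependent class $\D$, which depends only on $\C$ and $r$.

Below we define $r$ pairs of equivalence relations by formulas that depend only on $r$. Let $c\ge1$ be large enough for Lemma~\ref{lem:grid} to apply to all these pairs. The remaining constants are chosen in the following order.
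\begin{itemize}
\item Put $m_0=4rc$, and take $\eta$ from Lemma~\ref{lem:clustering} for $\D$, $\eps$, and $m_0$. We may assume that $1/\eta$ is an integer. Put $n_0=4/\eta$.
\item Take $s$ from Lemma~\ref{lem:resolution} for $R=2r$ and $\eta$. Put $k_0=t2^t$, where $t=s+2^s$.
\item Put $k_1=(4rck_0)^c$.
\end{itemize}

Given $G$ and $B$, compute $S$ by Lemma~\ref{lem:resolution} and put $\Gamma=\Gamma_S$. The closed neighborhoods of $H=H(G,S,P)$ have size at most $\eta|P|$. So Lemma~\ref{lem:clustering} gives sets $P_1,\dots,P_m$ and $A$. These sets satisfy property 1. In particular, the sets $N^\Gamma_r(P_j)$ are pairwise disjoint.

Let $P'$ be a union of some of the sets $P_j$, and let $i<r$. No edge of $\Gamma$ joins $N^\Gamma_i(P')$ to the complement of $N^\Gamma_{i+1}(P')$. By Observation~\ref{obs:traces},
\begin{equation}\label{eq:newtraces}
\text{the vertices of $N^\Gamma_i(P')$ have at most $k_0$ traces on $V\setminus N^\Gamma_{i+1}(P')$.}
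\end{equation}
The complement of $B_{i+1}\cap N^\Gamma_{i+1}(P')$ is the union of $V\setminus B_{i+1}$ and $V\setminus N^\Gamma_{i+1}(P')$. A trace on this union is determined by the traces on its two parts. This proves property 3, for any choice of $J\subseteq\{1,\dots,m\}$.

It remains to choose $J$. Fix $i<r$, and consider two equivalence relations on $\bigcup_{j\le m}B_i^{\{j\}}$:
\begin{itemize}
\item $x\sim_1x'$ if $x$ and $x'$ have the same trace on $V\setminus B_{i+1}$;
\item $x\sim_2x'$ if, for some $j$, both vertices lie in $N^\Gamma_i(P_j)$ and have the same trace on $V\setminus N^\Gamma_{i+1}(P_j)$.
\end{itemize}
Both relations are first-order definable from the six colors $S$, $P$, $A$, $\bigcup_jP_j$, $B_i$, and $B_{i+1}$, by formulas that depend only on $i$ and $r$. Indeed, $\Gamma$ and $H$ are definable in this way, and by property 3 of Lemma~\ref{lem:clustering}, so is the relation of lying in the same set $P_j$. These are the formulas used to choose $c$. They depend on none of the other constants.

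The relation $\sim_1$ has at most $k_1$ classes. By \eqref{eq:newtraces}, the relation $\sim_2$ has at most $mk_0$ classes. By Lemma~\ref{lem:grid}, their common refinement has at most
\[
c\,mk_0\,k_1^{1-1/c}+ck_1
\]
classes. Each of these classes lies in a single set $B_i^{\{j\}}$, and its vertices have the same trace on $V\setminus B^{\{j\}}_{i+1}$. Hence the number of indices $j$ for which $B_i^{\{j\}}$ has more than $k_1$ traces on $V\setminus B^{\{j\}}_{i+1}$ is at most
\[
c\,mk_0\,k_1^{-1/c}+c\ \le\ \frac m{4r}+\frac m{4r}.
\]
Summing over $i<r$, at most $m/2$ of the barriers $B^{\{j\}}$ have order greater than $k_1$. Let $J$ consist of the other indices. Then property 4 holds and $|J|\ge m/2\ge2$. Property 2 follows from property 2 of Lemma~\ref{lem:clustering}.
\end{proof}

\subsection{Proof of the partition theorem}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
We may assume that $1/\eps$ is an integer greater than $1$. Take $n_0,k_0,k_1$ from Lemma~\ref{lem:splitting} and put $k=k_0k_1$. We describe a recursive procedure. Its input is an $r$-barrier $B$ of order at most $k_1$ such that $P=B_0$ is nonempty. Its output is a set $Y\subseteq P$ with
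\begin{equation}\label{eq:size}
|Y|\ge(|P|/n_0)^{1-\eps},
\end{equation}
together with an $(r,k)$-decomposition of $Y$ whose barriers consist of subsets of $B_r$.

If $|P|<n_0$, return a single vertex $v\in P$ with the barrier $(\{v\},\dots,\{v\})$, which has order $1$.

Otherwise, apply Lemma~\ref{lem:splitting}, and number the pieces so that $J=\{1,\dots,|J|\}$. For each $j\in J$, the barrier $B^{\{j\}}$ has order at most $k_1$, and its innermost set is $P_j$, a proper subset of $P$. Call the procedure on this barrier to obtain $Y_j\subseteq P_j$, and let $Y=\bigcup_jY_j$. Property 2 of the lemma gives \eqref{eq:size}.

Join the decompositions of the sets $Y_j$ one after another. For each $j\ge2$, this creates a node with leaf set $Y_1\cup\dots\cup Y_j$, and we give it the barrier $B^{\{1,\dots,j\}}$. By property 3, this barrier has order at most $k$. Its innermost set contains $Y_1\cup\dots\cup Y_j$, and by property 1 its outermost set avoids all later pieces. The barriers inherited from the decomposition of $Y_j$ lie in $B_r^{\{j\}}\subseteq N^\Gamma_r(P_j)$, so they avoid all other pieces. Thus we have an $(r,k)$-decomposition of $Y$. The pieces are disjoint and there are at least two of them, so the procedure makes $O(n)$ calls in total.

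To partition $V$, let $U$ be the set of vertices not yet assigned to a part. Run the procedure on the barrier $(U,V,\dots,V)$, which has order $1$. Make its output $Y$ a new part, and repeat. By concavity and \eqref{eq:size}, each round decreases $|U|^\eps$ by at least
\[
\eps\,|U|^{\eps-1}|Y|\ \ge\ \eps/n_0 .
\]
So there are at most $(n_0/\eps)\,n^\eps$ parts.
\end{proof}

\subsection{Proof of the approximation theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r\ge1$ from Theorem~\ref{thm:exact}, and first fix $\eps>0$. Compute a partition $Y_1,\dots,Y_p$ of $V$ by Theorem~\ref{thm:partition}. For each part, find a heaviest solution contained in it by Theorem~\ref{thm:exact}. Return the best of these solutions.

Let $\bar X$ be an optimal solution. By monotonicity, its restrictions to $Y_1,\dots,Y_p$ are solutions, and their weights sum to the weight of $\bar X$. So one of them has at least a $1/p$ fraction of that weight, and the ratio is at most $p=O(n^\eps)$. The running time is $O(n^a)$, where $a$ depends only on $\C$ and $\phi$.

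It remains to obtain one algorithm that works for all $\eps$. The algorithm above is a single program, which depends on $\eps$ only through the three integers $1/\eps$, $1/\eta$, and $k_1$. Run it for every triple of positive integers that are at most $\log n$, and stop each run after $n^{a+1}$ steps. Discard a run if it does not finish, or if the decompositions it computes are not valid. Validity can be checked in polynomial time. By Theorem~\ref{thm:exact}, every remaining run returns a solution. Also solve the problem for the partition into singletons, which gives ratio at most $n$. Return the best solution found.

This takes polynomial time. For each fixed $\eps$ and all sufficiently large $n$, the correct triple is among those tried, and its run finishes in time. So the ratio is $O(n^\eps)$ for every $\eps>0$.
\end{proof}

\end{document}
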